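# Structure Learning for Quantum Hamiltonians from Metastable States

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existing algorithms that learn the interaction graph of a quantum Hamiltonian from thermal data require Gibbs states, which slowly mixing systems do not reach. We show that metastable states suffice. For $k$-local Hamiltonians on $n$ qubits, at any fixed temperature and accuracy, we give an estimator that uses $O(\log n)$ copies of a metastable state and $O(n^k\log n)$ classical operations. It needs only non-adaptive single-qubit measurements. It assumes bounded interaction strength per qubit, but no lattice and no bound on the degree. This answers two open questions of Bergamaschi: whether structure can be learned from metastable states, and whether two-body structure can be learned in time $\widetilde O(n^2)$ from logarithmically many copies. The bounds are non-asymptotic. Their dependence on the accuracy $\epsilon$ is exponential in a power of $1/\epsilon$.

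## 1. Introduction

Recovering interactions from thermal data is well understood for classical spin systems. The graph of an Ising model can be learned at any fixed temperature from $O(\log n)$ samples in time $\widetilde O(n^2)$ [6]. Bounded degree can be replaced by bounded interaction strength per site [15], and equilibrium samples can be replaced by metastable ones [14].

For noncommuting Hamiltonians, most results [2, 3, 7, 11] make two assumptions. One is that the interaction graph is known. The other is that the data are copies of the Gibbs state, although preparing it may take exponential time. What thermal dynamics does produce in polynomial time is a metastable state [5], which can be far from the Gibbs state even locally.

On lattices, each assumption has been removed separately. Bergamaschi [4] learns an unknown graph from Gibbs states in time $n^{\mathrm{poly}(\beta)}$, where $\beta$ is the inverse temperature. The coefficients on a known graph can be learned from metastable states [4, 20, 23]. Bergamaschi asks whether both assumptions can be removed at once (see also [23]). He also asks whether the time for two-body interactions can be lowered to $\widetilde O(n^2)$ with an optimal number of samples.

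We answer both questions at every fixed accuracy. In outline, the argument resembles work of Schweinberger and Stewart [18] on exponential-family random graphs. They combine concentration of empirical means with a separation inequality valid on the whole parameter space, which spares them from computing or inverting the mean-value map. We combine concentration and separation for states that need not belong to the model. There are three consequences:

- The interaction graph can be recovered without waiting for equilibrium.
- The dependence of sample size and time on $n$ matches the classical algorithms [6, 15].
- Long-range interactions can be learned from $O(\log n)$ copies, which settles the dependence on $n$ of the sample size in a question of Chen, Anshu and Nguyen [7].

Section 2 describes the model. Section 3 presents the main idea and the results, and Section 4 compares them with earlier work. Proofs are in the supplement.

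## 2. Hamiltonians of bounded width and metastable states

Let $\mathcal P_w$ be the set of Pauli strings on $n\ge2$ qubits with weight at most $w$. A *Hamiltonian* is a real combination $U=\sum_{P\in\mathcal P_k\setminus\{I\}}u_PP$. We write $L_U=[U,\cdot\,]$.

*Definition. Width.* The width of $U$ is $\operatorname{wd}(U)=\max_j\sum_{P:\,j\in\operatorname{supp}P}|u_P|$.

The unknown Hamiltonian $H=\sum_P\theta_PP$ includes the factor $\beta$, so its Gibbs state is $\rho_H\propto e^{-H}$. We assume $\operatorname{wd}(H)\le b$, where $b\ge1$. Only $k$ and $b$ are known.

Thermal dynamics is modeled, as in [4, 5, 20, 23], by the generator of Chen, Kastoryano and Gilyén [8]. For a single-qubit Pauli $A$, the generator $\mathcal L_{H,A}$ has jump operators and rates
$$\hat A(\omega)=(2\pi)^{-1/4}e^{-(\omega-L_H)^2/4}A,\qquad \Gamma(\omega)=e^{-\max(\omega+1/2,\,0)},$$
together with the coherent term that gives detailed balance. Its entropy production in a full-rank state $\tau$ is
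$$\mathrm{EP}_{H,A}(\tau)=-\operatorname{tr}\big(\mathcal L_{H,A}[\tau]\,(\log\tau+H)\big).$$
We write $\mathcal L_{H,j}$ and $\mathrm{EP}_{H,j}$ for the sums over $A\in\{X_j,Y_j,Z_j\}$.

*Definition. Metastable state* [4]. A state $\sigma$ is $\zeta$-metastable if $\|\mathcal L_{H,j}[\sigma]\|_1\le\zeta$ for every qubit $j$.

We use only one consequence of metastability: on few-qubit operators, the logarithm of the state generates nearly the same dynamics as $H$.

*Definition. Locally thermal state.* A state $\sigma$ is $(w,\xi)$-thermal for $H$ if there is a full-rank *reference state* $\tau$ such that, with $M=[-\log\tau,\cdot\,]$,
$$|\operatorname{tr}((\sigma-\tau)P)|\le\xi,\qquad \big\|(e^{itL_H}P-e^{itM}P)\,\tau^{1/2}\big\|_2\le\xi$$
for all $P\in\mathcal P_w$ and $|t|\le1$.

The Gibbs state is $(w,0)$-thermal for every $w$.

*Notation.* The operator, trace and Hilbert–Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. The sum of the moduli of the Pauli coefficients of $X$ is $|X|$. We put $s=\tau^{1/2}$, $\langle X,Y\rangle=\operatorname{tr}(\tau X^\dagger Y)$ and $\|X\|_\tau=\|Xs\|_2$. The map $M$ is self-adjoint for this inner product. Constants $c,C,C_1,\dots>0$ depend only on $k$ and $b$ unless stated otherwise, and $c,C$ may change between occurrences.

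**Proposition 1.** *Let $0<\eta<1$, and suppose that one of the following holds.*

1. *The state $\sigma$ has full rank and $\mathrm{EP}_{H,j}(\sigma)\le\eta$ for all $j$.*
2. *The state $\sigma$ is $(\eta/n)$-metastable.*
3. *The state $\sigma$ is $\eta$-metastable, and $H$ has finite range under some unknown placement of the qubits in $\mathbb Z^D$.*

*Then $\sigma$ is $(w,\,Cw\,\eta^{c/w})$-thermal for every $w\ge1$. In case 3 the constants also depend on $D$ and the range.*

## 3. Concentration and consistency results

### 3.1. Main idea: separation without a mean-value map

The argument of [18] has three parts. The empirical means concentrate. The estimator does at least as well as the true parameter on an estimating function built from those means. A separation inequality then forces it to be close to the true parameter.

We cannot match moments with $\rho_H$, because its moments are hard to compute and differ from those of $\sigma$. Instead, we imagine coupling qubit $i$ to a heat bath for a candidate Hamiltonian $K$, and we let $F_K(U)$ be the rate at which the energy $U$ would fall. The bath lowers the free energy of $K$. It cannot appreciably lower the free energy of $H$, because $\sigma$ is metastable. The entropy cancels in the difference, so $F_K(K-H)$ is nearly nonnegative. We show that it is bounded away from zero whenever $K$ is wrong at qubit $i$.

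It remains to find candidates for which $F_K(K-H)$ is small. In [18] the neighborhoods that carry the dependence are observed. Here they are not, and enumerating them would make the exponent of $n$ depend on $b$. We grow them layer by layer, using one online learner per layer. Each learner needs a number of rounds that does not depend on $n$.

### 3.2. Concentration results for Pauli statistics

Take $N$ independent copies of $\sigma$, and measure every qubit in an independent uniformly random Pauli basis [12]. For a string $P$ of weight $r$, a copy scores $3^r$ times the product of the outcomes on $\operatorname{supp}P$ if the bases there agree with $P$, and $0$ otherwise. Let $\hat\mu_P$ be the mean score.

**Proposition 2.** *For all $w\ge1$ and $\xi>0$,*
$$\mathbb P\Big(\max_{P\in\mathcal P_w}|\hat\mu_P-\operatorname{tr}(\sigma P)|>\xi\Big)\le2(3n+1)^w\exp\Big(-\frac{N\xi^2}{2\cdot9^w}\Big).$$

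The scores are unbiased and bounded by $3^w$, so this is Hoeffding's inequality with a union bound. We do not tabulate the $\hat\mu_P$. Each is computed when needed, in $O(wN)$ operations.

### 3.3. The estimating function

Fix a qubit $i$, a bandwidth $\Omega\ge1$ and a time $T\ge\Omega$. For a candidate $K$ and a single-qubit Pauli $A$, put
$$J_t=e^{itL_K}E(L_K)A,\qquad E(\mu)=e^{-\mu/4-\mu^2/(8\Omega)}. \tag{3.1}$$
Lemma 2 gives an approximation $\tilde J_t=p_t(L_K)A$ for $|t|\le T$. The polynomial $p_t$ has degree at most $\ell=\lceil e^{CT}\rceil$ and does not depend on $K$ or $n$. Define
$$F_K(U)=-\sum_{A\in\{X_i,Y_i,Z_i\}}\operatorname{Re}\int_{-T}^{T}\frac{1-4\mathrm it}{\cosh2\pi t}\,\big\langle\tilde J_t,[U,\tilde J_t]\big\rangle\,dt. \tag{3.2}$$
This is linear in $U$. It depends on $\tau$ only through means of Pauli strings of weight at most $C\ell$. We measure the error at qubit $i$ by
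$$\|U\|_{(i)}^2=\sum_{A\in\{X_i,Y_i,Z_i\}}\|[U,A]\|_\tau^2 .$$

**Proposition 3.** *There are $C_1,C_2$ with the following property. Let $\Omega\ge C_2$, $T=(C_1+1)\Omega$ and $W\ge e^{C_2\Omega}$. Let $\sigma$ be $(W,e^{-W})$-thermal for $H$, with reference state $\tau$. Then every $K$ with $\operatorname{wd}(K)\le4b$ satisfies*
$$\|K-H\|_{(i)}^2\le e^{C_1\Omega}F_K(K-H)+Ce^{-c\Omega}.$$

**Proposition 4.** *In the setting of Proposition 3, with $C_2$ large enough, suppose that the means $\operatorname{tr}(\tau P)$, $P\in\mathcal P_W$, can be queried with error at most $2e^{-W}$. Then a deterministic algorithm, using at most $e^Wn^{k-1}$ queries and arithmetic operations, finds a list of Hamiltonians of width at most $4b$ over which $F_K(K-H)$ has average at most $e^{-T}$.*

### 3.4. Estimators

Let $H_i$ be the sum of the terms of $H$ that act on qubit $i$. The estimator $\hat H_i$ is the corresponding part of the average of the list in Proposition 4.

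**Theorem 1.** *For all $k$ and $b$ there is a constant $C_3$ with the following property. Let $\epsilon,\delta\in(0,1/2)$ and $W=\lceil\epsilon^{-C_3}\rceil$. Let $\operatorname{wd}(H)\le b$, and let $\sigma$ be $(W,e^{-W})$-thermal for $H$. From*
$$N=\lceil e^{6W}\log(n/\delta)\rceil$$
*copies of $\sigma$, measured as in Section 3.2, all $\hat H_i$ can be computed in $e^{O(W)}n^k\log(n/\delta)$ arithmetic operations. With probability at least $1-\delta$, the following hold for every $i$.*

*(a) $\|\hat H_i-H_i\|_{(i)}\le\epsilon$.*

*(b) Every coefficient of weight $k$ in $\hat H_i-H_i$ has modulus at most $\epsilon$.*

*(c) Suppose also that $\sum_{P:\,j\in\operatorname{supp}P,\ \theta_P\ne0}|\theta_P|^q\le\Delta$ for all $j$, with known $q\in[0,1)$ and $\Delta$, and let $C_3$ depend on $q$ and $\Delta$ as well. Then, within the same bounds, one obtains $\hat H_i'$ with $|\hat H_i'-H_i|\le\epsilon$.*

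Part (c) recovers coefficients of all weights. The case $q=0$ is bounded degree. Two-body couplings that decay like a power larger than $D$ of the distance in $\mathbb Z^D$ satisfy the condition with some $q<1$.

**Corollary 1.** *Fix $k$, $b$ and $\alpha>0$. There is $\eta>0$, independent of $n$, such that the following holds under any of the conditions of Proposition 1. With probability at least $1-\delta$, from $O(\log(n/\delta))$ copies and in $O(n^k\log(n/\delta))$ operations, one can output:*

- *for $k=2$, a graph that contains every pair with a coupling of modulus at least $\alpha$, and no pair without a coupling;*
- *for any $k$, the exact set of terms of $H$, if $H$ has degree at most a fixed $\Delta$ and its nonzero coefficients have modulus at least $\alpha$.*

*Remark 1. Terms of lower weight.* Some condition is needed in (c). Compare
$$H=-\sum_{j\ge2}Z_j-\frac{Z_1}{n-1}\sum_{j\ge2}Z_j,\qquad H'=-\sum_{j\ge2}Z_j-\tanh(1)\,Z_1 .$$
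By Hoeffding's lemma, the relative entropy of $\rho_{H'}$ with respect to $\rho_H$ is at most $1/(2n-2)$. Learning the coefficient of $Z_1$ therefore takes $\Omega(n)$ copies.

*Remark 2. Sharpness.* The order $\log n$ is necessary even for Gibbs states on a known graph [11]. The factor $\exp(\epsilon^{-C})$ has the same form as in Bresler's classical bound [6], and we do not expect it to be optimal. On a lattice with couplings bounded below, Corollary 1 supplies the set of terms, after which the algorithm of [4] can refine the coefficients.

## 4. Comparison with existing results

The table shows the dependence on $n$ at fixed temperature and accuracy.

| Work | Input | Interactions | Graph | Copies | Time |
|---|---|---|---|---|---|
| [7] | Gibbs | bounded degree | known | $\log n$ | $n\log n$ |
| [16] | Gibbs, high temperature | bounded degree | unknown | $\log n$ | polynomial |
| [4] | Gibbs | lattice | unknown | $\log n$ | $n^{\mathrm{poly}(\beta)}$ |
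| [4, 20, 23] | metastable | lattice | known | $\log n$ | $\widetilde O(n)$ |
| Theorem 1 | metastable | bounded width | unknown | $\log n$ | $n^k\log n$ |

The lattice results have nearly optimal dependence on $\epsilon$, and in that respect they are stronger than ours. Results on the SYK model [1, 17] use Gibbs states and random couplings of unbounded width, and are not comparable.

Several ingredients come from earlier work.

- The function (3.2) is a truncated form of Bergamaschi's stationarity test [4], applied to a generator of the type in [9]. Yang [23] uses such a test as a descent direction on a known lattice.
- Lemma 3 adds a spectral cutoff to known inequalities between entropy production and approximate detailed balance [5, 10, 20]. Its integral representation is that of [5].
- Passing from single-qubit operators to products follows [5]. Frequency truncation and extraction of coefficients follow [2, 7].
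- Analytic continuation in time, as in Lemma 2, is used in [21].

The new steps are the separation inequality for metastable states without geometry and the nested online algorithm.

## 5. Discussion

At fixed accuracy, learning quantum interactions from metastable states has the same cost in $n$ as the classical algorithms [6, 15] have at equilibrium. Two questions remain open here. The first is whether the dependence on $1/\epsilon$ can be made polynomial at the same cost in $n$. The second is whether the factor $1/n$ in case 2 of Proposition 1 can be removed on arbitrary graphs. Our tolerance is independent of $n$ on lattices, and on all graphs when metastability is measured by entropy production.

# Supplement

Appendices A, B and C prove Proposition 1, Proposition 3, and the remaining results. Auxiliary lemmas are in Appendix D.

For $\Lambda\ge1$ we use the filter
$$g_\Lambda(\mu)=\int h_\Lambda(t)e^{it\mu}dt=\int_{-\Lambda}^{\Lambda}\frac{e^{-(\mu-\omega)^2/(4\Lambda)}}{\sqrt{4\pi\Lambda}}\,d\omega,\qquad h_\Lambda(t)=\frac{\sin\Lambda t}{\pi t}\,e^{-\Lambda t^2}.$$
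On the real line it is even, takes values in $[0,1]$, and satisfies $|\mu g_\Lambda(\mu)|\le C\Lambda$.

The operator (3.1) can be written as
$$J_t=\int\kappa(u)\,e^{i(t+u)L_K}A\,du,\qquad |\kappa(u)|=\sqrt{2\Omega/\pi}\;e^{\Omega/8-2\Omega u^2}. \tag{S.1}$$
Hence $\|L_K^rJ_t\|\le Ce^{\Omega/8}$ for $r\le2$ when $\operatorname{wd}(K)\le4b$. Also $J_t^\dagger=e^{L_K/2}J_t$. The failure of detailed balance is measured by
$$D_t=J_ts-sJ_t^\dagger,\qquad d_K(A;\tau)^2=\int\frac{\|D_t\|_2^2}{\cosh2\pi t}\,dt .$$

## A. Proofs: Metastable states

We use three published facts.

**(F1)** The maps $e^{u\mathcal L_{H,j}}$, $u\ge0$, are channels that fix $\rho_H$. They act only on qubit $j$ and the qubits on which $H$ acts [8].

**(F2)** For full-rank $\tau$, with $Z=e^{itL_H}\hat A(\omega)$,
$$\iint\frac{\Gamma(\omega)}{\cosh2\pi t}\,\big\|Zs-s\,e^{L_H/2}Z\big\|_2^2\,d\omega\,dt\le C\,\mathrm{EP}_{H,A}(\tau).$$
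See [20, Theorem B.1], restated in [23, Section 2].

**(F3)** Let $H$ have finite range on $\mathbb Z^D$, and let $H'$ keep the terms inside the ball of radius $r$ around the qubit of $A$. Then $\|\mathcal L_{H,A}-\mathcal L_{H',A}\|_{1\to1}\le Ce^{-cr}$ [4, Lemma A.4 and Corollary A.6]. The Lieb–Robinson bound gives $\|e^{itL_H}A-e^{itL_{H'}}A\|\le C\min(1,e^{C|t|-cr})$; see [23, Section 2].

**Proof of Proposition 1.** The function $E$ is a Gaussian of variance $4\Omega>2$. So $E(L_H)A=\int\psi(\omega)\hat A(\omega)\,d\omega$, where $\psi$ is a Gaussian with center $-\Omega$, variance $4\Omega-2$ and height at most $e^{C\Omega}$. Since $\int\psi^2/\Gamma\le e^{C\Omega}$, the Cauchy–Schwarz inequality and (F2) give
$$d_H(A;\tau)^2\le e^{C\Omega}\,\mathrm{EP}_{H,A}(\tau). \tag{A.1}$$

*Single qubits.* We claim that some full-rank $\tau$ with $\|\tau-\sigma\|_1\le\eta$ satisfies
$$d_H(A;\tau)\le e^{C\Omega}\eta^c\quad\text{for all single-qubit Paulis }A\text{ and all }\Omega\ge1. \tag{A.2}$$
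In case 1, take $\tau=\sigma$ and use (A.1).

In cases 2 and 3, let $\zeta=\eta/n$ and $\zeta=\eta$, respectively. Choose a full-rank $2\zeta$-metastable state $\tau$ with $\|\tau-\sigma\|_1\le\zeta$. Fix a qubit $j$. In case 2, let $S$ be the set of all qubits. In case 3, let $S$ be the ball of radius $r=\lceil C\log(2/\zeta)\rceil$ around $j$. Let $H'$ keep the terms inside $S$. Then $\|\mathcal L_{H',j}[\tau]\|_1\le3\zeta$.

The states $\tau_u=e^{u\mathcal L_{H',j}}[\tau]$ have full rank, and $\|\tau_u-\tau\|_1\le3\zeta$ for $0\le u\le1$. They all have the same marginal outside $S$, so their entropies differ by the same amount as their conditional entropies. Continuity of conditional entropy [22] and $\|H'\|\le b|S|$ bound the drop in free energy:
$$\int_0^1\mathrm{EP}_{H',j}(\tau_u)\,du\le C\big(\zeta|S|+\sqrt\zeta\big)\le C\sqrt\eta .$$
By (A.1), some $u$ satisfies $d_{H'}(A;\tau_u)\le e^{C\Omega}\eta^{1/4}$ for the three Paulis $A$ at $j$.

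Since $\|\tau_u^{1/2}-\tau^{1/2}\|_2^2\le\|\tau_u-\tau\|_1$, replacing $\tau_u$ by $\tau$ changes $d_{H'}$ by at most $Ce^{\Omega/8}\sqrt\zeta$. In case 3, (S.1) and (F3) show that replacing $H'$ by $H$ changes $J_t$ by at most $e^{C\Omega+|t|-cr}$ in norm. This proves (A.2).

*Products.* Let $P=A_1\cdots A_m$ with $m\le w$, and put $B_a=g_\Omega(L_H)A_a$. By Lemma 1, $\|B_a-A_a\|\le Ce^{-c\Omega}$. Suppose this is at most $1/w$. Then all partial products of the $B_a$ have norm at most $e$, and $\|P-B_1\cdots B_m\|\le Cwe^{-c\Omega}$.

For $|u|\le1$, the operator $(e^{iuL_H}-e^{iuM})(B_1\cdots B_m)$ is the sum over $a$ of
$$e^{iuM}(B_1\cdots B_{a-1})\cdot(e^{iuL_H}B_a-e^{iuM}B_a)\cdot e^{iuL_H}(B_{a+1}\cdots B_m).$$
Multiply on the right by $s$. Move $s$ to the left through the last $m-a$ factors by Lemma 4(b). Each move has error at most $e^{C\Omega}\eta^c$ and leaves a factor of norm at most $e^{C\Omega}$ on the right. Then apply Lemma 4(a) to the middle factor. This gives
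$$\|e^{iuL_H}P-e^{iuM}P\|_\tau\le Cwe^{-c\Omega}+e^{C\Omega w}\eta^c .$$
Take $\Omega=c'\log(1/\eta)/w$ with $c'$ small. If $\Omega<1$ or $Ce^{-c\Omega}>1/w$, the asserted bound exceeds $2$ for suitable constants and holds trivially. ∎

## B. Proofs: The separation inequality

**Proof of Proposition 3.** Write $L=L_K$ and $V=K-H$. Fix $A\in\{X_i,Y_i,Z_i\}$ and put $d=d_K(A;\tau)$.

*The defect bounds the error.* Lemmas 1 and 4(a) and the thermal property give, for $0<u\le1$,
$$\|e^{iuL}A-e^{iuL_H}A\|_\tau\le e^{C\Omega}d+Ce^{-c\Omega}.$$
By Taylor's formula, the left side is at least $u\|[V,A]\|_\tau-Cu^2$. Take $u=e^{-c\Omega/2}$. For a constant $C_1$ that does not depend on $T$, we obtain
$$\|[V,A]\|_\tau^2\le\tfrac18e^{C_1\Omega}d^2+Ce^{-c\Omega}. \tag{B.1}$$

*Replacing $H$ by $-\log\tau$.* By Lemma 2, the operators $\tilde J_t$ and $L\tilde J_t$ have weight at most $C\ell$ and coefficient sum at most $e^{C\ell}$. Let $\Pi=g_\Lambda(M)$, where $\Lambda$ is a large constant multiple of $\ell$. For $C_2$ large, Lemma 1 shows that
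$$\|(1-\Pi)\tilde J_t\|_\tau,\quad\|(1-\Pi)L\tilde J_t\|_\tau,\quad\|(L_H-\Pi M)\tilde J_t\|_\tau$$
are at most $e^{-T^2}$. By Lemma 2, $J_t-\tilde J_t$ and $L(J_t-\tilde J_t)$ have norm at most $Ce^{-T^2}$. The map $\Pi M$ has norm at most $C\Lambda\le e^{CT}$ with respect to $\|\cdot\|_\tau$. Put
$$z(t)=\langle J_t,\Pi(L-M)J_t\rangle .$$
Then, for $|t|\le T$,
$$\big|\langle\tilde J_t,[V,\tilde J_t]\rangle-z(t)\big|\le e^{CT-T^2},\qquad \operatorname{tr}(D_t^\dagger\,\Pi D_t)\ge\|D_t\|_2^2-e^{CT-T^2}. \tag{B.2}$$
The second bound uses $\|(1-\Pi)D_t\|_2\le2\|(1-\Pi)J_t\|_\tau$.

*The estimating function bounds the defect.* Let $\mathcal N(t)=\langle J_t,\Pi J_t\rangle$. Its first two derivatives are bounded by $Ce^{\Omega/4}$. Since $\langle J_t,\Pi MJ_t\rangle$ is real, $\mathcal N'=-2\operatorname{Im}z$. Lemma 3 states that
$$-\operatorname{Re}z(t)+(\vartheta*\mathcal N'')(t)\ge\tfrac18\operatorname{tr}(D_t^\dagger\,\Pi D_t). \tag{B.3}$$
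We also have
$$\int_{\mathbb R}\frac{(\vartheta*\mathcal N'')(t)}{\cosh2\pi t}\,dt=\int_{\mathbb R}\frac{2t\,\mathcal N'(t)}{\cosh2\pi t}\,dt. \tag{B.4}$$
Indeed, $\mathcal N$ is a finite combination of exponentials $e^{itx}$, and for each of them both sides equal $-x\sinh(x/4)/(4\cosh^2(x/4))$.

Integrate (B.3) against $1/\cosh2\pi t$ over $[-T,T]$. Restricting to this interval changes each side of (B.4), and the integral defining $d^2$, by at most $CTe^{\Omega/4-2\pi T}$. Together with (B.2), this gives for large $\Omega$
$$-\operatorname{Re}\int_{-T}^T\frac{1-4\mathrm it}{\cosh2\pi t}\,\langle\tilde J_t,[V,\tilde J_t]\rangle\,dt\ge\frac{d^2}8-e^{-T}.$$
Insert this in (B.1), use $e^{C_1\Omega-T}=e^{-\Omega}$, and sum over $A$. ∎

## C. Proofs: Estimators

**Proof of Proposition 4.** We use the Hilbert seminorm $\|\cdot\|_{\mathcal H}$ and the level functions defined before Lemma 2. That lemma gives a number $G=e^{CT}$ such that, whenever $\operatorname{wd}(K)\le4b$,
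$$|F_K(U)|\le G\|U\|_{\mathcal H}. \tag{C.1}$$
If $\lambda$ is a level function for $K$, and $U$ acts only on qubits with $\lambda\ge r$, it also gives
$$|F_K(U)|\le Ge^{-r}\operatorname{wd}(U). \tag{C.2}$$
Put $\gamma=e^{-2T}$ and $r_*=\lceil\log(bG/\gamma)\rceil\le CT$.

*One learner.* Let $\mathcal D\subset\mathcal P_k\setminus\{I\}$ be a dictionary and $R\ge1$ a radius, and put $\Theta=RG/\gamma$. In round $t$ the learner plays $U_t\in\operatorname{span}\mathcal D$. It then receives a linear functional $f_t$ that satisfies (C.1) and may depend on $U_t$. We construct a learner with $m=\lceil2^k\Theta^2\rceil$ rounds such that:

- each $U_t$ has at most $\Theta^C$ terms and width at most $2b$;
- every $U^\circ\in\operatorname{span}\mathcal D$ with $|U^\circ|\le R$ and $\operatorname{wd}(U^\circ)\le b$ satisfies
$$\frac1m\sum_{t\le m}f_t(U_t-U^\circ)\le3\gamma. \tag{C.3}$$

We follow the regularized leader [19]. Write $U(z)=\sum_{P\in\mathcal D}(z_P^+-z_P^-)P$, where $z\ge0$ has total mass at most $R$. Let $y_j(z)$ be the mass on strings that act on qubit $j$. With $\iota=\gamma/G^2$ and $M_0=1+2^k\iota mGR$, set
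$$\Phi_t(z)=\iota\sum_{t'<t}f_{t'}(U(z))+\|U(z)\|_{\mathcal H}^2+M_0\sum_j(y_j(z)-b)_+^2 .$$
Let $z_t^*$ be a minimizer and $U_t^*=U(z_t^*)$. Strong convexity gives
$$\Phi_t(z)\ge\Phi_t(z_t^*)+\|U(z)-U_t^*\|_{\mathcal H}^2 .$$
Adding these inequalities for consecutive rounds gives $\|U_t^*-U_{t+1}^*\|_{\mathcal H}\le\iota G/2$. Also,
$$\iota f_t(U_{t+1}^*)\le\Phi_{t+1}(z_{t+1}^*)-\Phi_t(z_t^*).$$
Sum over $t$ and compare with $U^\circ$, which incurs no penalty. This yields
$$\sum_tf_t(U_{t+1}^*-U^\circ)\le\|U^\circ\|_{\mathcal H}^2/\iota\le2^kR^2/\iota\le m\gamma .$$

The learner plays $U_t=U(z_t)$, where $z_t$ minimizes $\Phi_t$ to within $(\gamma/G)^2$. Then $\|U_t-U_t^*\|_{\mathcal H}\le\gamma/G$, and (C.3) follows. Moreover $\Phi_t(z_t)\le\Phi_t(0)+1=1$. By the choice of $M_0$, this forces $y_j(z_t)\le b+1\le2b$ for all $j$.

We compute $z_t$ by the Frank–Wolfe method [13], started at $0$. The second derivatives of $\Phi_t$ are bounded entrywise by $CM_0$. If gradient entries are known to within $\epsilon_0$, then $v$ steps give a point with at most $v$ nonzero entries and optimality gap at most $CM_0R^2/v+2R\epsilon_0$. So $v=\lceil\Theta^C\rceil$ and $\epsilon_0=\Theta^{-C}$ suffice. Each step scans $\mathcal D$ once.

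*Nesting the learners.* Let $S_0=\{i\}$. A call at level $r<r_*$ is given disjoint sets $S_0,\dots,S_r$ and the current plays $U^{(0)},\dots,U^{(r-1)}$ of the earlier levels. Its dictionary $\mathcal D_r$ consists of the strings in $\mathcal P_k$ that meet $S_r$ and avoid $S_0,\dots,S_{r-1}$. It starts a fresh learner with radius $R_r$. Here $R_0=b$, and $R_{r+1}$ is $bk$ times the bound on the number of terms of a play at level $r$. Each round has three steps.

1. Obtain the play $U^{(r)}$. Let $S_{r+1}$ be the set of qubits outside $S_r$ on which it acts.
2. If $r+1<r_*$, call level $r+1$. Otherwise append $K=U^{(0)}+\dots+U^{(r)}$ to the list.
3. Give the learner the average of $F_K$ over all $K$ appended during this round.

By construction $R_r\ge b|S_r|$. Each qubit is acted on by at most two levels, so every listed $K$ has width at most $4b$. The function equal to $r$ on $S_r$ for $r<r_*$, and to $r_*$ elsewhere, is a level function for $K$.

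Let $H^{(r)}$ be the part of $H$ in $\mathcal D_r$, and let $H^{\mathrm{out}}=H-\sum_rH^{(r)}$. Then
$$F_K(K-H)=\sum_{r<r_*}F_K(U^{(r)}-H^{(r)})-F_K(H^{\mathrm{out}}).$$
During a call at level $r$, the operator $H^{(r)}$ is fixed and is an admissible $U^\circ$. Every round at that level appends the same number of Hamiltonians. So (C.3) bounds the list average of the $r$th summand by $3\gamma$. By (C.2), $|F_K(H^{\mathrm{out}})|\le\gamma$. The total is at most $(3r_*+1)\gamma\le e^{-T}$.

*Cost.* The numbers $\Theta_r=R_rG/\gamma$ satisfy $\Theta_{r+1}\le\Theta_r^C$, so $\Theta_r\le\exp(e^{CT})$ for $r\le r_*$. A bound of the same form holds for the length of the list and for the number of Pauli terms in each $K$ and $\tilde J_t$. It also holds for $|\mathcal D_r|/n^{k-1}$.

Each number $F_K(P)$ or $\langle P,P'\rangle_{\mathcal H}$ is a combination of means of Pauli strings of weight at most $C\ell$. The number of terms and the sum of the moduli of the coefficients are at most $\exp(e^{CT})$. The integral in (3.2) involves only the coefficients of $p_t$ and is computed once. For $C_2$ large, query error $2e^{-W}$ therefore gives the required precision, and the cost is at most $e^Wn^{k-1}$. ∎

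**Proof of Theorem 1.** Take $\Omega=C'\log(1/\epsilon)$ with $C'$ large. Then choose $C_3$ so that $W\ge e^{C_2\Omega}$. By Proposition 2, with probability at least $1-\delta$,
$$|\hat\mu_P-\operatorname{tr}(\tau P)|\le2e^{-W}\quad\text{for all }P\in\mathcal P_W .$$
The rest of the argument is deterministic. Run Proposition 4 for every $i$, at a cost of $O(WN)$ operations per query. By convexity and Proposition 3,
$$\|\hat H_i-H_i\|_{(i)}\le\delta_k:=Ce^{-c\Omega}.$$
This proves (a).

For a string $P$ acting on $i$, choose $A$ at $i$ that anticommutes with $P$. The coefficient of $PA$ in $[U,A]$ has modulus $2|u_P|$, and $PA$ has the same support as $P$. Lemma 5 now gives (b).

For (c), we proceed through $r=k,k-1,\dots,1$. Let $H_i^{>r}$ and $H_i^{\le r}$ be the parts of $H_i$ of weight above $r$ and at most $r$. Suppose we have $Y_r$ with $|Y_r-H_i^{>r}|\le\delta_r$, starting from $Y_k=0$.

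Use the Frank–Wolfe method to minimize $\|\hat H_i-Y_r-U\|_{(i)}^2$ to within $\delta_r^2$. Here $U$ ranges over operators with $|U|\le b$ whose terms act on $i$ and have weight at most $r$. Since $H_i^{\le r}$ is feasible, the triangle inequality gives $\|U-H_i^{\le r}\|_{(i)}\le C\delta_r$. By Lemma 5, the coefficients of weight $r$ in $U$ have error at most $\epsilon_r=C\delta_r^c$.

Keep those of modulus above $2\epsilon_r$, and add the corresponding terms to $Y_r$ to form $Y_{r-1}$. The error in each coefficient is at most $\min(|\theta_P|,3\epsilon_r)$. So we may take $\delta_{r-1}=\delta_r+\Delta(3\epsilon_r)^{1-q}$. For $C'$ large we have $\delta_0\le\epsilon$, and we output $\hat H_i'=Y_0$. ∎

**Proof of Corollary 1.** Take $\epsilon=\min(\alpha,1)/3$, and choose $\eta$ so that $CW\eta^{c/W}\le e^{-W}$. Apply Proposition 1 and Theorem 1(b) or (c). Keep the terms whose estimated coefficient has modulus above $\alpha/2$. ∎

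## D. Proofs: Auxiliary lemmas

Let $\operatorname{wd}(K)\le4b$, $L=L_K$ and $a_0=1/(32bk)$. If $P\in\mathcal P_w$, then $|LP|\le8bw$ and $LP$ has weight at most $w+k$. Iterating gives
$$|L^rP|\le(8bk)^r\,w(w+1)\cdots(w+r-1). \tag{D.1}$$
So $|e^{izL}P|\le2^w$ for $|z|\le a_0$. Real times preserve the operator norm, so $\|e^{izL}P\|\le2^w$ for $|\operatorname{Im}z|\le a_0$.

**Lemma 1.** *Let $X\in\operatorname{span}\mathcal P_w$ and $\Lambda\ge1$. Then $\|X-g_\Lambda(L)X\|\le C2^we^{-c\Lambda}|X|$. Also $\|e^{L/2}g_\Lambda(L)X\|\le e^{C\Lambda}\|X\|$, and this second bound holds with $M$ in place of $L$. If $\tau$ is the reference state of a $(w,\xi)$-thermal state, then*
$$\|X-g_\Lambda(M)X\|_\tau+\|L_HX-Mg_\Lambda(M)X\|_\tau\le C(4^we^{-c\Lambda}+\Lambda^2\xi)\,|X|.$$

**Proof.** In $\int h_\Lambda(t)e^{itL}X\,dt$, move the contour below $0$ and split the sine into exponentials. Move the part containing $e^{\pm i\Lambda t}$ to $\operatorname{Im}t=\pm a_0$. The residue at $0$ is $X$. The remaining integrals are at most $Ce^{-\Lambda(a_0-a_0^2)}2^w|X|$, which proves the first bound. Shifting the contour by $i/2$ proves the second.

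For the third, apply the first bound with $K=H$ to $X$ and to $L_HX$. The functions $g_\Lambda(\mu)$ and $\mu g_\Lambda(\mu)$ have time kernels bounded by $C\Lambda^2e^{-\Lambda t^2}$. Replacing $e^{itL_H}X$ by $e^{itM}X$ in these integrals costs at most $\xi|X|$ for $|t|\le1$, and at most $2|X|$ otherwise. ∎

For a single-qubit Pauli $A$, put $\partial_AX=AXA-X$. For a string $Q$, let $\partial_Q$ be the product of these commuting maps over its letters, with $\partial_I$ the identity. For a Hamiltonian $U$, let $U_Q$ be the sum of its terms that agree with $Q$ on $\operatorname{supp}Q$. Define
$$\|U\|_{\mathcal H}^2=\sum_{Q\ne I}\|U_Q\|_\tau^2 .$$
If $P$ and $P'$ have the same non-identity letter on $m$ qubits, then $\langle P,P'\rangle_{\mathcal H}=(2^m-1)\operatorname{Re}\operatorname{tr}(\tau PP')$. In particular, $\|U\|_{\mathcal H}^2\le2^k|U|^2$.

A *level function* for $K$ is a function $\lambda\ge0$ on the qubits that vanishes at $i$ and varies by at most $1$ on each term of $K$. Let $\lambda(Q)$ be its maximum on $\operatorname{supp}Q$, with $\lambda(I)=0$, and put
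$$\|X\|_\lambda=\sum_{Q\in\mathcal P_k}e^{\lambda(Q)}\|\partial_QX\| .$$

**Lemma 2.** *Let $\lambda$ be a level function for $K$.*

*(a) $\|[U,X]\|_\tau\le\|X\|_\lambda\|U\|_{\mathcal H}$. If $U$ acts only where $\lambda\ge r$, then $\|[U,X]\|\le e^{-r}\|X\|_\lambda\operatorname{wd}(U)$.*

*(b) $\|e^{itL}X\|_\lambda\le e^{C|t|}\|X\|_\lambda$ for real $t$.*

*(c) Let $A$ act on qubit $i$, let $T$ be large, and let $1\le\Omega\le T$. For $|t|\le T$ there are polynomials $p_t$ of degree at most $\ell=\lceil e^{CT}\rceil$, independent of $K$, $\lambda$ and $n$, such that $\tilde J_t=p_t(L)A$ satisfies*
$$\|\tilde J_t-J_t\|_\lambda\le e^{-T^2},\qquad\|\tilde J_t\|_\lambda\le e^{CT},\qquad|\tilde J_t|\le e^{C\ell}.$$

**Proof.** (a) Conjugation by $P$ is the product of the maps $1+\partial_{P_j}$ over its letters $P_j$. Since $[P,X]=(PXP-X)P$, expanding the product gives
$$[U,X]=\sum_{Q\ne I}(\partial_QX)\,U_Q .$$
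Both bounds follow, the second because $\|U_Q\|\le\operatorname{wd}(U)$.

(b) Write $K=\sum u_PP$ and $X(t)=e^{itL}X$. Commutation with a term that avoids $\operatorname{supp}Q$ commutes with $\partial_Q$, and these terms together generate isometries. For a term $P$ that meets $\operatorname{supp}Q$, let $Q_0$ be the part of $Q$ outside $\operatorname{supp}P$. Then
$$\|\partial_Q[P,X]\|\le2^k\|[P,\partial_{Q_0}X]\|\le2^k\sum_{j\in\operatorname{supp}P}\|\partial_{Q_0P_j}X\| .$$
The string $Q'=Q_0P_j$ lies in $\mathcal P_k$, and $\lambda(Q)\le\lambda(Q')+1$. Given $Q'$, there are at most $k$ choices of $j$. The terms $P$ at $j$ have total weight at most $4b$, and each leaves at most $4^k$ choices of $Q$. Duhamel's formula therefore gives, for $t\ge0$,
$$\|X(t)\|_\lambda\le\|X\|_\lambda+C\int_0^t\|X(u)\|_\lambda\,du .$$
Apply Grönwall's inequality. For $t<0$, replace $K$ by $-K$.

(c) The strings in $L^rA$ have weight at most $1+kr$ and level at most $r$. So $\|L^rA\|_\lambda\le C(r+1)^ke^r|L^rA|$. By (D.1) and (b),
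$$\|e^{izL}A\|_\lambda\le Ce^{C|\operatorname{Re}z|}\quad\text{for }|\operatorname{Im}z|\le a_0 .$$
The function $\varphi(v)=\frac{2a_0}\pi\log\frac{1+v}{1-v}$ maps the unit disc onto the interior of this strip. Expand
$$e^{i\varphi(v)L}A=\sum_rv^r\chi_r(L)A,$$
where $\chi_r$ is a polynomial of degree at most $r$. Cauchy's estimate on $|v|=1-1/(r+2)$ gives $\|\chi_r(L)A\|_\lambda\le C(r+1)^C$. On $|v|=1/2$ we have $|\varphi|\le a_0$, so $|\chi_r(L)A|\le2^{r+1}$.

Real times of modulus at most $2T$ correspond to $|v|\le1-e^{-CT}$. Truncating the series at $\ell=\lceil e^{C'T}\rceil$ leaves an error of at most $e^{-2T^2}$ in $\|\cdot\|_\lambda$. Insert the truncated series in (S.1), and discard $|u|>T$. By (b), the discarded part has norm at most $e^{CT-2T^2}$. The three bounds follow. ∎

Let $\vartheta$ be the function with $\int\vartheta(t)e^{itx}dt=\tanh(x/4)/(2x)$. It is integrable, because the right side and its derivative are square integrable.

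**Lemma 3.** *Let $\tau$ be any full-rank state. Let $\Pi=g(M)$, where $g\ge0$ is even, and let $\mathcal N(t)=\langle J_t,\Pi J_t\rangle$. Then, for all real $t$,*
$$\operatorname{Re}\langle J_t,\Pi(M-L)J_t\rangle+(\vartheta*\mathcal N'')(t)\ge\tfrac18\operatorname{tr}(D_t^\dagger\,\Pi D_t).$$

**Proof.** Write $J_t=e^{-L/4}B$, where $B$ is Hermitian. Decompose $B=\sum_\mu B_\mu$ with $LB_\mu=\mu B_\mu$, so that $B_\mu^\dagger=B_{-\mu}$. Work in an eigenbasis of $\tau$, with eigenvalues $p_a$. The map $M$ multiplies entry $(a,c)$ by $\nu=\log(p_c/p_a)$. Put $x=\mu-\nu$ and $y=\mu'-\nu$. The left side equals
$$\sum_{a,c}g(\nu)\sqrt{p_ap_c}\sum_{\mu,\mu'}\overline{(B_\mu)_{ac}}\,(B_{\mu'})_{ac}\;e^{-(x+y)/4}\Big(-\frac{x+y}2-\frac{x-y}2\tanh\frac{x-y}4\Big).$$
The substitution $(a,c,\mu,\mu')\mapsto(c,a,-\mu',-\mu)$ sends $(x,y)$ to $(-y,-x)$ and preserves the other factors. Averaging the two expressions replaces the function of $(x,y)$ by
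$$\mathcal K(x,y)=\frac{x\sinh(y/2)+y\sinh(x/2)}{2\cosh((x-y)/4)} .$$

For $|\varrho|<1/4$ and real $v$, let
$$\varpi(\varrho,v)=\operatorname{Re}\frac1{\cos2\pi(\varrho+iv)}=\frac{\cos2\pi\varrho\,\cosh2\pi v}{\cos^22\pi\varrho+\sinh^22\pi v}>0 .$$
A contour shift gives $\int e^{ivx}\varpi(\varrho,v)\,dv=\cosh(\varrho x)/(2\cosh(x/4))$. Integrating over $\varrho$ then gives
$$\mathcal K(x,y)=2\iint xy\,e^{\varrho(x+y)+iv(y-x)}\,\varpi\,dv\,d\varrho .$$
With $\phi_{ac}(z)=\sum_\mu(B_\mu)_{ac}e^{z(\mu-\nu)}$, the left side of the lemma becomes
$$2\sum_{a,c}g(\nu)\sqrt{p_ap_c}\iint|\phi_{ac}'(\varrho+iv)|^2\,\varpi\,dv\,d\varrho .$$

Put $r=1/4-|\varrho|$. If $|v|\le r$, then $4r\le\cos2\pi\varrho\le2\pi r$ and $|\sinh2\pi v|\le9.3\,r$. Hence $\varpi\ge1/(32r)$ there. Integrate $\phi_{ac}'$ from $-1/4$ to $1/4$ along the path $\varrho\mapsto\varrho+iur$, apply Cauchy–Schwarz, and average over $u\in[-1,1]$:
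$$|\phi_{ac}(-\tfrac14)-\phi_{ac}(\tfrac14)|^2\le\iint_{|v|\le r}\frac{|\phi_{ac}'|^2}{2r}\le16\iint|\phi_{ac}'|^2\,\varpi .$$
Finally, $(D_t)_{ac}=(p_ap_c)^{1/4}\big(\phi_{ac}(-\tfrac14)-\phi_{ac}(\tfrac14)\big)$. ∎

**Lemma 4.** *Let $\tau$ have full rank, and put $B=g_\Omega(L)A$ and $d=d_K(A;\tau)$. For $|u|\le1$:*

*(a) $\|e^{iuL}B-e^{iuM}B\|_\tau\le e^{C\Omega}d$;*

*(b) $\|(e^{iuL}B)s-s\,(e^{L/2}e^{iuL}B)\|_2\le e^{C\Omega}d$.*

**Proof.** Decompose $A=\sum A_\mu$ and use the notation of the preceding proof. Then
$$(D_t)_{ac}=\sqrt{p_c}\sum_\mu e^{it\mu}E(\mu)\big(1-e^{(\mu-\nu)/2}\big)(A_\mu)_{ac}.$$
The entries of $(e^{iuL}B-e^{iuM}B)s$, and of the matrix in (b), are given by the same sum with $e^{it\mu}$ replaced by
$$m_\nu(\mu)=\frac{g_\Omega(\mu)}{E(\mu)}\cdot\frac{e^{iu\mu}-e^{iu\nu}}{1-e^{(\mu-\nu)/2}}\qquad\text{and}\qquad m_\nu(\mu)=\frac{g_\Omega(\mu)}{E(\mu)}\,e^{iu\mu},$$
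respectively.

In the strip $|\operatorname{Im}\mu|\le2\pi$, the second factor in each product is holomorphic and bounded, uniformly in $\nu$ and $u$. Let $x=\operatorname{Re}\mu$. The inequality $(x-\omega)^2\ge\frac23x^2-2\omega^2$ gives
$$|g_\Omega(\mu)/E(\mu)|\le e^{C\Omega}e^{|x|/4-x^2/(24\Omega)} .$$
A contour shift now yields $m_\nu(\mu)=\int\check m_\nu(t)e^{it\mu}dt$ with $|\check m_\nu(t)|\le e^{C\Omega-2\pi|t|}$. Each entry therefore equals $\int\check m_\nu(t)(D_t)_{ac}\,dt$. Apply Cauchy–Schwarz with weight $1/\cosh2\pi t$, and sum over $a$ and $c$. ∎

**Lemma 5.** *Let $\tau$ be the reference state of a $(k,\xi)$-thermal state. Let $Y=\sum_{P\in\mathcal P_r}y_PP$, with $r\le k$ and $\|Y\|\le10b$. Then $|y_P|\le C(\|Y\|_\tau+\xi)^c$ for every $P$ of weight $r$.*

**Proof.** Average $\pm QYQ$ over the $4^r$ strings $Q$ on $\operatorname{supp}P$, taking the plus sign when $Q$ commutes with $P$. Only strings that agree with $P$ on its support survive. Since $Y$ has weight at most $r$, the average is $y_PP$. Hence $|y_P|\le\max_Q\|YQs\|_2$.

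We have $(g_\Lambda(M)Q)\,s=s\,(e^{M/2}g_\Lambda(M)Q)$. Lemma 1 therefore gives
$$\|YQs\|_2\le e^{C\Lambda}\|Y\|_\tau+C(e^{-c\Lambda}+\Lambda^2\xi).$$
Take $\Lambda=\max\{1,\,c'\log(1/(\|Y\|_\tau+\xi))\}$ with $c'$ small. ∎
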